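# Dyadic sets and integrable measure equivalence of polycyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a virtually polycyclic group. When $\Gamma$ has polynomial growth, its integrable measure equivalence class was determined by Austin and by Delabie, Llosa Isenrich and Tessera. We treat exponential growth. We attach to $\Gamma$ a Carnot algebra and a finite set of linear forms on its first layer, and prove that this pair is invariant under integrable measure equivalence. For a class of groups which contains every $\mathbb Z^n\rtimes\mathbb Z$, and every $\mathbb Z^n\rtimes\mathbb Z^d$ with semisimple action, we show by means of dyadic grids that the invariant is complete. We also show that no polycyclic group outside this class is integrably measure equivalent to one inside it.

## 1 Introduction

Let $\Gamma$ and $\Gamma'$ be finitely generated groups. They are *measure equivalent* if they have commuting measure-preserving actions on a measure space, each with a fundamental domain of finite measure. They are *$L^p$ measure equivalent* if, in addition, the word lengths of the two associated cocycles can be taken in $L^p$. For $p=1$ one speaks of *integrable measure equivalence*, or IME [2].

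All infinite amenable groups are measure equivalent, by the Ornstein–Weiss theorem. In contrast, Austin [1] proved that IME groups of polynomial growth have the same Carnot algebra, and Delabie, Llosa Isenrich and Tessera [10] proved the converse. The question of how far such rigidity extends beyond polynomial growth goes back to [1], and polycyclic groups of exponential growth are the natural next case.

Two general IME invariants are known: volume growth (Bowen's appendix to [1]) and the isoperimetric profile [8]. Neither distinguishes between these groups, and we know of no earlier proof that they form more than one IME class. In the positive direction, Delabie, Koivisto and Tessera [9] showed that lattices in Sol, lamplighter groups and solvable Baumslag–Solitar groups are $L^p$ measure equivalent for all finite $p$. See [6] for couplings between lamplighter-like groups.

In this paper we attach to every virtually polycyclic group a *type* $(\mathfrak c,\mathcal B)$. Here $\mathfrak c$ is the Carnot algebra of the largest nilpotent quotient of a triangulable Lie model of the group, and $\mathcal B$ is obtained by adding up the roots that lie on each ray. We prove that the type is an IME invariant (Theorem 5.1).

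We then single out the *horospherical* groups (Definition 2.2). These include all $\mathbb Z^n\rtimes\mathbb Z$ and all $\mathbb Z^n\rtimes\mathbb Z^d$ with semisimple action. Our main result (Theorem 5.2) says that *a virtually polycyclic group is IME to a given horospherical group of exponential growth if and only if it is horospherical and has the same type*. In particular, there are infinitely many IME classes. When neither group is horospherical we obtain only the necessary condition.

The method comes from harmonic analysis on $ax+b$ groups. Hebisch and Steger [13] replaced balls by Calderón–Zygmund sets, which are exponentially long in the horizontal direction. Liu, Vallarino and Yang [15] arranged such sets in a dyadic grid, in which a parent has measure comparable to that of its children. We construct grids in which each parent has exactly two children, of equal measure. The grids of two different groups are then isomorphic, and the isomorphism yields a coupling (Section 3). For the converse, averaging over Calderón–Zygmund sets shows that an integrable cocycle is, at any given scale, Lipschitz on a set of large measure (Section 4).

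Several other ideas are borrowed. Couplings were obtained from Følner tilings in [8], and from maps between finite approximations in [9]. Step 2 in the proof of Theorem 3.2 is essentially the construction of [10]. Lemma 4.1 imitates Hajłasz's pointwise inequality for Sobolev functions. Lemma 4.2(i) is a case of an ergodic theorem of Cornulier and Tessera [5], and Lemma 4.3 follows [1, 3]. Grouping roots by rays is customary for higher rank abelian actions, where it gives the coarse Lyapunov spaces.

We end with some notation. Word length is written $|g|$, or $|g|_H$ to specify the group, and $B_r=\{|g|\le r\}$, where $B_1$ is a compact symmetric generating neighbourhood of $e$. Haar measure is $\rho$. A set is *$R$-separated* if $|gh^{-1}|>R$ for any two distinct elements $g,h$ of it. The symbols $\lesssim$ and $\sim$ hide multiplicative constants, and $C$ may change between occurrences. *Tight* means bounded in probability, and $o_P(n)$ is a quantity whose ratio to $n$ tends to $0$ in probability. Objects attached to a second group carry a prime.

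## 2 Preliminaries

We shall need couplings of Lie groups as well as of discrete ones.

**Definition 2.1.** Let $G,G'$ be unimodular, compactly generated, second countable locally compact groups. A *coupling* is a standard Borel space $\Omega$ with a nonzero measure, commuting measure-preserving actions of $G$ and $G'$, a $G$-equivariant Borel map $\pi:\Omega\to G$ and a $G'$-equivariant Borel map $\pi':\Omega\to G'$. Preimages of compact sets are required to have finite measure.

Then $\Omega\cong G'\times\Omega/G'$, the space $\Omega/G'$ carries a finite $G$-invariant measure, and the same holds with the groups exchanged. The formulas
$$c_0(g,\omega)=\pi'(g\omega)^{-1}\pi'(\omega),\qquad c_0'(g',\omega)=\pi(g'\omega)^{-1}\pi(\omega)$$
define cocycles over $\Omega/G'$ and $\Omega/G$. The coupling is $L^p$ if all the functions $|c_0(g,\cdot)|$ and $|c'_0(g',\cdot)|$ are in $L^p$.

The existence of an $L^p$ coupling is an equivalence relation [2, Appendix A]. It is no restriction that the equivariance holds everywhere [14]. By ergodic decomposition, the coupling may be taken ergodic. For an $L^1$ coupling, $g\mapsto\int|c_0(g,\cdot)|$ is measurable, symmetric and subadditive. It is therefore locally bounded, and hence at most $C|g|$.

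A simply connected solvable Lie group $G$ is *triangulable* if all the maps $\operatorname{ad}Y$ have real spectrum. Every virtually polycyclic group $\Gamma$ has a torsion-free subgroup of finite index which is a cocompact lattice in some $G\rtimes T$, with $G$ unimodular and triangulable and $T$ a compact group of automorphisms. This follows from [17, Theorem 4.28] and the real shadow construction [7]; see also [4]. We call $G$ a *model* of $\Gamma$. The lattice acts freely, properly and cocompactly on $G$, by isometries of a left-invariant metric. Using $G\rtimes T$ as a coupling, we see that $\Gamma$ and $G$ are $L^p$ measure equivalent for all $p$.

Fix a Cartan subalgebra $\mathfrak h$ of $\mathfrak g$, and put $H=\exp\mathfrak h$. Any two Cartan subalgebras are conjugate, and $H$ is the normalizer of $\mathfrak h$. Write $\mathfrak g=\mathfrak h\oplus\bigoplus_{\alpha\ne0}\mathfrak g_\alpha$ for the generalized root decomposition. The roots $\alpha$ are linear forms on $V=\mathfrak g/[\mathfrak g,\mathfrak g]$. We write $\operatorname{ab}:G\to V$ for the projection, and apply linear maps on $V$ also to elements of $\mathfrak g$ and $G$. An element of $\mathfrak h$ is *regular* if no root vanishes on it.

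The spaces $\mathfrak g_\alpha$ generate a nilpotent ideal $\mathfrak n$. Put $N=\exp\mathfrak n$. Then $G=NH$, and $Q=G/N$ is nilpotent. Let $\bar g$ be the image of $g$ in $Q$. Let $\mathfrak c=V_1\oplus\dots\oplus V_s$ be the graded algebra of the lower central series of $\mathfrak q$, so that $V_1=V$.

**Definition 2.2.** For each open ray $\xi\subset V^*$ containing a root, put
$$\beta=\sum_{\alpha\in\xi}(\dim\mathfrak g_\alpha)\,\alpha,\qquad \mathfrak n_\beta=\bigoplus_{\alpha\in\xi}\mathfrak g_\alpha,\qquad N_\beta=\exp\mathfrak n_\beta .$$
Let $\mathcal B$ be the set of these forms $\beta$. The *type* of $G$ is $(\mathfrak c,\mathcal B)$. Two groups have the *same type* if there is a graded isomorphism $\mathfrak c\to\mathfrak c'$ whose restriction $L$ to $V$ satisfies $\mathcal B'\circ L=\mathcal B$. We call $G$ *horospherical* if

- (H1) $[\mathfrak n_\beta,\mathfrak n_\gamma]=0$ for distinct $\beta,\gamma\in\mathcal B$;
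- (H2) $[v,\mathfrak n_\beta]=0$ whenever $v\in\mathfrak h$ and $\beta(v)=0$.

We use the same words for $\Gamma$. By Section 5, the choice of model does not matter.

The growth is exponential exactly when $\mathcal B\ne\emptyset$. A horospherical group has the form $(\prod_\beta N_\beta)\rtimes Q$, with $Q=H$. An element $q\in Q$ acts on $N_\beta$ by $\phi_{\beta(q)/\log2}$, where $\phi_t=2^{tD_\beta}$ and $D_\beta$ is a derivation with positive eigenvalues and trace $1$.

We recall three standard facts on a simply connected nilpotent group, stated for $Q$. Identify $Q$ with $\mathfrak q$ by the exponential map, and $\mathfrak q$ with $\mathfrak c$ by splitting the lower central series. Let $\delta_r$ multiply $V_w$ by $r^w$.

- (N1) We have $1+|z|_Q\sim1+\max_w\|z_w\|^{1/w}$. In particular, the measure of balls is doubling.
- (N2) For $r\ge1$, the bracket $\delta_r^{-1}[\delta_r\cdot,\delta_r\cdot]$ differs from that of $\mathfrak c$ by $O(1/r)$. By the Campbell–Hausdorff formula, an ordered product of vectors with bounded sum of norms is bounded. It is a Lipschitz function of the bracket, and of the sequence of vectors in the $\ell^1$ norm.
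- (N3) If $Y_1,\dots,Y_m$ generate the Lie algebra and $r\ge1$, each element of length at most $r$ is a product of boundedly many factors $\exp(tY_i)$ with $|t|\lesssim r$. To see this, lift to a free nilpotent group and dilate.

Part (iii) of the next lemma provides the Calderón–Zygmund sets. For such sets on general amenable Lie groups, see [12, 19].

**Lemma 2.3.** *Let $G$ be unimodular and triangulable, and let $r\ge1$.*

*(i) For $u\in N$ and $h\in H$, we have $1+|u|\sim\log(2+\|\log u\|)$ and $1+|h|\sim|\bar h|_Q+\log(2+|h|_H)$.*

*(ii) Each $g\in B_r$ is a product of boundedly many factors, each lying in $B_1$ or equal to $\exp(nv)$, with $n\in\mathbb Z$, $|n|\lesssim r$ and $v$ in a fixed finite subset of $\mathfrak h$.*

*(iii) There is a compact set $F_r$ such that $F_r^*=F_rB_r$ satisfies $F_r^*\subset B_{Cr}$ and $0<\rho(F_r^*)\le C\rho(F_r)$.*

*Proof.* The first estimate in (i) is the theorem of Guivarc'h and Osin [11, 16]. Any $g$ can be written as $uh_0$, with $u\in N$, $h_0\in H$ and $|h_0|_H\lesssim|\bar g|_Q$. If $g\in H$, then $u\in H\cap N$, so $1+|u|\sim\log(2+|u|_H)$ by (N1). This gives the second estimate.

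For (ii), apply (N3) to $h_0$, and to $u$ with root vectors as generators. A factor $\exp Y$ with $Y\in\mathfrak g_\alpha$ and $\|Y\|\le e^{Cr}$ lies in $\exp(nv)B_1\exp(-nv)$, where $v$ is a fixed regular element and $|n|\lesssim r$.

For (iii), let $U$ be the ball of radius $e^{\kappa r}$ in $N$, with $\kappa$ so large that $B_{4r}\cap N\subset U$. Put $F_r=UB_r$. By (i), $F_r^*\subset B_{Cr}$. Integration along the cosets of $N$ gives
$$\rho(F_r)\ge\rho_N(U)\rho_Q(\bar B_r),\qquad \rho(F_r^*)\le\rho_N(U^2)\rho_Q(\bar B_{2r}).$$
Doubling in $N$ and in $Q$ completes the proof. ∎

## 3 A dyadic grid on horospherical groups

The aim of this section is to couple horospherical groups of the same type. We begin with binary expansions in a simply connected nilpotent group $M$.

Choose a basis $e_1,\dots,e_m$ of its Lie algebra such that each $M_i=\exp\operatorname{span}(e_i,\dots,e_m)$ is normal. Then $M_i/M_{i+1}$ is central in $M/M_{i+1}$. Let $x_i:M_i\to\mathbb R$ be the continuous homomorphism with kernel $M_{i+1}$ and $x_i(\exp e_i)=1$.

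Fix weights $w_i>0$, and elements $\sigma_{i,l}\in M_i$, $l\in\mathbb Z$, with $x_i(\sigma_{i,l})=2^l$. We say that $\sigma_{i,l}$ has *kind* $i$ and *height* $l/w_i$. List these elements as $(\sigma_j)_{j\in\mathbb Z}$, with nondecreasing heights $t_j$, and assume that $\sum_{j\le0}\|\log\sigma_j\|<\infty$. Let $T_k$ be the set of products
$$\sigma_k^{\epsilon_k}\sigma_{k-1}^{\epsilon_{k-1}}\cdots,\qquad \epsilon_j\in\{0,1\},$$
in which infinitely many *digits* $\epsilon_j$ of each kind vanish. Let $T(t)$ be the largest $T_k$ with $t_k\le t$.

**Lemma 3.1.** *(i) The digits of a point of $T_k$ are unique, and they are independent and fair under normalized Haar measure. In particular, $T_{k+1}=T_k\sqcup\sigma_{k+1}T_k$.*

*(ii) Let $z\in M$ and $t_*\le t_k$. Suppose that*
$$|x_i|\le C_02^{w_it}\quad\text{on }M_i\cap T(t)^{-1}T(t)z,\qquad\text{for all $i$ and all }t\ge t_*.\tag{3.1}$$
*Then there is a function $J:T_k\to[t_*,t_k]$ with the following properties. If $gz\notin T_k$, then $J(g)=t_k$. If $gz\in T_k$, then $g$ and $gz$ have the same digits at heights above $J(g)$. For $0<\theta<\min w_i$, the mean of $2^{\theta(J-t_*)}$ is bounded in terms of $\theta$, $C_0$ and the weights.*

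*Proof.* Put $y_i=\sum_l\epsilon_{i,l}2^l$, where $\epsilon_{i,l}$ is the digit of $\sigma_{i,l}$. For fair digits, the $y_i$ are independent, and each is uniform on a dyadic interval $I_i$. Write the product as $\Psi(y)$. Let $y^{<i}$ be $y$ with $y_i,\dots,y_m$ replaced by $0$. By centrality,
$$\Psi(y)\equiv\Psi(y^{<i})\exp(y_ie_i)\pmod{M_{i+1}}.\tag{3.2}$$
So the $i$-th Mal'cev coordinate of $\Psi(y)$ is $y_i$ plus a Borel function of $y_1,\dots,y_{i-1}$. Hence $\Psi$ is injective and preserves measure. This proves (i).

For (ii), we solve $\Psi(\tilde y)=\Psi(y)z$ one coordinate at a time, starting with $J_0=t_*$. Suppose that $\tilde y_1,\dots,\tilde y_{i-1}$ solve the equation modulo $M_i$ and depend only on $y^{<i}$. Suppose also that they have the same digits as $y_1,\dots,y_{i-1}$ above height $J_{i-1}$. By (3.2), the equation modulo $M_{i+1}$ reads
$$\tilde y_i-y_i=x_i\big(\Psi(\tilde y^{<i})^{-1}\Psi(y^{<i})z\big).$$
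The common leading factors cancel. The right side is therefore at most $C_02^{w_iJ_{i-1}}$ in absolute value, and it depends only on $y^{<i}$.

If $\tilde y_i\notin I_i$, then $\Psi(y)z\notin T_k$, and we stop and set $J_i=\dots=J_m=t_k$. Otherwise, let $J_i$ be the least $t\ge J_{i-1}$ above which the digits of $y_i$ and $\tilde y_i$ agree.

Let $J_{i-1}\le t<t_k$. The event $J_i>t$ forces $y_i$ and $\tilde y_i$ into different dyadic intervals of length $2^{\lfloor w_it\rfloor+1}$, and $I_i$ is a union of such intervals. Given $y^{<i}$, this has probability at most $C_02^{-w_i(t-J_{i-1})}$. Thus $2^{\theta(J_i-J_{i-1})}$ has bounded conditional mean, and $J=J_m$ has the required properties. ∎

**Theorem 3.2.** *Let $\Gamma$ and $\Gamma'$ be horospherical groups of exponential growth with the same type, and let $s$ be the step of $\mathfrak c$. Then they are $L^p$ measure equivalent for $1\le p<s/(s-1)$. If some isomorphism $Q\to Q'$ matches $\mathcal B$ with $\mathcal B'$, this holds for all finite $p$.*

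*Proof.* Identify $(\mathfrak c',\mathcal B')$ with $(\mathfrak c,\mathcal B)$. We proceed in four steps.

**Step 1.** We first match the grids of $N_\beta$ and $N'_\beta$. Choose the subgroups $M_i\subset N_\beta$ normal in $G$. Then $x_i\circ\phi_t=2^{w_it}x_i$, where the $w_i$ are the eigenvalues of $D_\beta$. Put $\sigma_{i,l}=\phi_{l/w_i}(\exp e_i)$.

Since $\phi_t$ contracts exponentially as $t\to-\infty$, all the sets $\phi_{-t}T(t)$ lie in one compact set. Hence (3.1) holds, with a uniform constant, whenever $\phi_{-t_*}(z)$ lies in a fixed compact set.

Since $\sum w_i=1$, we have $t_j=j+O(1)$, and the same is true in $N'_\beta$. Let $\psi_\beta:T_k\to T'_k$ be the map that keeps the sequence $(\epsilon_j)$. It is a bijection modulo null sets, and it multiplies measure by a constant independent of $k$. If $u$ and $\tilde u$ have the same digits above height $J$, then
$$\psi_\beta(u)^{-1}\psi_\beta(\tilde u)\in\phi'_J(K'),\tag{3.3}$$
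where $K'\subset N'_\beta$ is a fixed compact set.

**Step 2.** We next match $Q$ and $Q'$. Take a homogeneous basis $(e_i)$ of $\mathfrak c$, with nondecreasing degrees $w_i$. In both groups use $\sigma_{i,l}=\exp(2^le_i)$, listed in the same order. By (N2), (3.1) holds with $t_*=0$ for bounded $z$. The map $\psi_0$ that keeps the digits preserves the first layer, so $\beta\circ\psi_0=\beta$ for all $\beta\in\mathcal B$.

Suppose that $z$ is bounded, and that $q$ and $qz$ have the same digits above height $J\ge0$. Then $z$ and $\psi_0(q)^{-1}\psi_0(qz)$ are the same word in elements $\sigma_j^{\pm1}$ of height at most $J$, evaluated in $Q$ and in $Q'$ respectively. After applying $\delta_{2^{-J}}$, the letters have bounded sum of norms. By (N2), the two values then differ by $O(2^{-J})$. The first value is itself $O(2^{-J})$. By (N1),
$$|\psi_0(q)^{-1}\psi_0(qz)|_{Q'}\lesssim2^{J(1-1/s)}.\tag{3.4}$$
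If $Q$ and $Q'$ are isomorphic as in the statement, we take that isomorphism for $\psi_0$ instead. The left side of (3.4) is then bounded.

**Step 3.** Let $A_k\subset G$ be the set of elements $g=(u_\beta)_\beta\,q$ with $q\in T_k\subset Q$ and $u_\beta\in T_{k^*}\subset N_\beta$. Here $k^*$ is so large that $k^*-\beta(q)/\log2\ge k$ for all such $q$ and all $\beta$. Define
$$f_k(g)=(\psi_\beta u_\beta)_\beta\,\psi_0(q),\qquad A'_k=f_k(A_k).$$

Let $z=(z_\beta)_\beta\,z_0\in B_R$, and put $t_\beta=\beta(q)/\log2$. Then $gz=(u_\beta\phi_{t_\beta}(z_\beta))_\beta\,qz_0$. Apply Lemma 3.1 in $Q$, and for fixed $q$ in each $N_\beta$ with $t_*=t_\beta$. Call the resulting functions $J_Q$ and $J_\beta$.

Suppose that $gz\in A_k$. Since $\beta\circ\psi_0=\beta$, (3.3) shows that the $N'_\beta$-component of $f_k(g)^{-1}f_k(gz)$ lies in $\phi'_{J_\beta-t_\beta}(K')$. With (3.4), this gives
$$|f_k(g)^{-1}f_k(gz)|\lesssim\sum_\beta(J_\beta-t_\beta)+2^{J_Q(1-1/s)}.$$
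Lemma 3.1 now yields, uniformly in $z\in B_R$ and for the stated $p$,
$$\rho(A_k\setminus A_kz^{-1})=o(\rho(A_k)),\qquad \int_{A_k\cap A_kz^{-1}}|f_k(g)^{-1}f_k(gz)|^p\,d\rho(g)\lesssim\rho(A_k).\tag{3.5}$$
By symmetry, the same estimates hold for $f_k^{-1}$.

**Step 4.** It remains to produce a coupling. Passing to subgroups of finite index, we let $\Gamma$ and $\Gamma'$ act freely on $G$ and $G'$, with bounded fundamental domains $D$ and $D'$. Normalize both domains to have measure $1$. Letting $\phi'_t$ act on a single factor $N'_\beta$ defines an automorphism of $G'$ that multiplies measure by $2^t$. Composing with a fixed such automorphism, we may assume that every $f_k$ preserves measure.

Put $p_\gamma=\rho(\gamma D\cap A_k)$ and $E_k=\{\gamma:p_\gamma\ge1/2\}$, and define $E'_k$ likewise. By (3.5), for each $\lambda\in\Gamma$,
$$\sum_\gamma p_\gamma(1-p_{\gamma\lambda})=o(\rho(A_k)).$$
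Hence $\rho(E_kD\,\triangle\,A_k)$ and $\#(E_k\lambda\setminus E_k)$ are $o(\rho(A_k))$. The same holds for $E'_k$.

The matrix $\rho(\gamma D\cap f_k^{-1}(\gamma'D'))$, indexed by $E_k\times E'_k$, is doubly substochastic, with total mass $(1-o(1))\#E_k$. By the Birkhoff–von Neumann theorem, its entries are the probabilities $P(\tau(\gamma)=\gamma')$ for some random partial bijection $\tau$.

If $\gamma$ and $\gamma\lambda$ lie in $\operatorname{dom}\tau$, compare the cells $\tau(\gamma)D'$ and $\tau(\gamma\lambda)D'$ with $f_k(g)$, and average over $g\in\gamma D\cap A_k$. The triangle inequality and (3.5) give
$$\mathbb E\sum_{\gamma:\ \gamma,\gamma\lambda\in\operatorname{dom}\tau}|\tau(\gamma)^{-1}\tau(\gamma\lambda)|^p\le C_\lambda\,\#E_k .$$

Choose $(\tau,\gamma)$, with $\gamma\in\operatorname{dom}\tau$, from the normalized product of the law of $\tau$ and counting measure. Let $\nu_k$ be the law of the partial bijection $\lambda\mapsto\tau(\gamma)^{-1}\tau(\gamma\lambda)$. Let $\nu$ be a limit point of the $\nu_k$, viewed as measures on the compact space of subsets of $\Gamma\times\Gamma'$. By the preceding estimates and their symmetric versions, $\nu$-almost every $\tau$ is a bijection $\Gamma\to\Gamma'$ fixing $e$. Moreover, $|\tau(\lambda)|$ and $|\tau^{-1}(\lambda')|$ lie in $L^p(\nu)$.

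Translation by $(\lambda,\lambda')^{-1}$, defined on the clopen set $\{\tau(\lambda)=\lambda'\}$, preserves each $\nu_k$, and hence $\nu$. So $\nu$ extends to a $\Gamma\times\Gamma'$-invariant measure on the space of all bijections. This is an $L^p$ coupling, with common fundamental domain $\{\tau(e)=e\}$. ∎

## 4 Calderón–Zygmund sets and integrable cocycles

In this section, $G$ and $G'$ are arbitrary unimodular triangulable groups, and $\Omega$ is an ergodic $L^1$ coupling between them.

Let $X=\pi'^{-1}(B'_1)\cong B_1'\times\Omega/G'$, with normalized measure $\mu$. Put
$$c(g,x)=\pi'(x)\,c_0(g,x)\,\pi'(x)^{-1},\qquad g\cdot x=g\,c(g,x)\,x .$$
This is the action of $G$ on the second factor of $X$, so it preserves $\mu$. The map $c$ is a cocycle over it, and $\int|c(g,\cdot)|\,d\mu\lesssim|g|$. The definitions give
$$g=\pi(g\cdot x)\,c'_0(g',x)\,\pi(x)^{-1},\qquad\text{where }g'=c(g,x).\tag{4.1}$$
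The points $g'x$ and $g\cdot x$ have the same image in $\Omega/G$, and the image of $\mu$ in $\Omega/G$ is absolutely continuous.

In (4.1), the element $g'$ depends on $x$ and has exponentially many possible values. We therefore need an estimate that holds for all group elements at once.

**Lemma 4.1.** *Let $G$ act on a probability space $Y$, preserving the measure. Let $\ell:G\times Y\to[0,\infty)$ be Borel, with $\ell(fg,y)\le\ell(f,gy)+\ell(g,y)$ and $\ell(g^{-1},gy)=\ell(g,y)$. For each $r\ge1$ there is a function $M_r$ on $Y$ such that*
$$\ell(g,y)\le M_r(y)+M_r(gy)\quad\text{for all }g\in B_r,\ y\in Y,\qquad \|M_r\|_1\le C\sup_{|f|\le Cr}\|\ell(f,\cdot)\|_1 .$$

*Proof.* Put $M_r(y)=\rho(F_r)^{-1}\int_{F_r^*}\ell(f,y)\,d\rho(f)$. Average the inequality $\ell(g,y)\le\ell(fg,y)+\ell(f,gy)$ over $f\in F_r$, and use Lemma 2.3(iii). ∎

The map $g\mapsto\int\operatorname{ab}c(g,x)\,d\mu$ is a measurable homomorphism. It therefore comes from a linear map $L:V\to V'$. Define $L':V'\to V$ symmetrically.

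**Lemma 4.2.** *(i) We have $\sup_{|g|\le r}\|\operatorname{ab}c(g,\cdot)-Lg\|_1=o(r)$. (ii) The maps $L$ and $L'$ are inverse to each other.*

*Proof.* (i) Let $v\in\mathfrak h$ and $a=\exp v$. By Birkhoff's theorem, $n^{-1}\operatorname{ab}c(a^n,x)$ converges as $n\to\pm\infty$, almost everywhere and in $L^1$, to a single function on $\Omega/G'$. We have
$$c(a^n,g\cdot x)\,c(g,x)=c(a^nga^{-n},a^n\cdot x)\,c(a^n,x).\tag{4.2}$$
So the limit is $g$-invariant whenever $|a^nga^{-n}|=o(|n|)$ in at least one direction.

For $g\in H$ this holds in both directions, by (N1). For $g\in\exp\mathfrak g_\alpha$ it holds in a direction where $n\alpha(v)\le0$, by Lemma 2.3(i). These elements generate $G$. By ergodicity the limit is constant, and so it equals $Lv$. Now (i) follows from Lemma 2.3(ii) and the cocycle identity.

(ii) Apply Lemma 4.1 to $G'$ and $\ell(g',\omega)=\|\operatorname{ab}c'_0(g',\omega)-L'g'\|$. By the symmetric version of (i), $M_r=o_P(r)$ on $X$. Take $g=a^n$ and $g'=c(g,x)$. With probability at least $1/2$ we have $|g'|\le Cn$, and then
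$$\ell(g',x)\le M_{Cn}(x)+M_{Cn}(g\cdot x)=o_P(n).$$
On the other hand, $\operatorname{ab}g'=nLv+o_P(n)$, and (4.1) gives $\operatorname{ab}c'_0(g',x)=n\operatorname{ab}a+o_P(n)$. Hence $L'L$ is the identity. By symmetry, so is $LL'$. ∎

**Lemma 4.3.** *For $v\in\mathfrak h$, we have $\delta_{1/n}\overline{c(\exp nv,x)}\to Lv$ almost everywhere. The map $L$ extends to a graded isomorphism $\mathfrak c\to\mathfrak c'$.*

*Proof.* Put $a=\exp v$, and let $m(x)$ be $1$ plus the Birkhoff average of $|c(a,\cdot)|$. Cut the product $c(a^n,x)$ into $k$ blocks of nearly equal size. For large $n$, each block has length at most $m(x)n/k$ and abelianization $nLv/k+o(n)$.

By (N1), the image of a block in $Q'$, rescaled by $\delta_{1/n}$, is $Lv/k+O_x(k^{-2})+o(1)$. By (N2), the product of these images is $Lv+O_x(1/k)+o(1)$. Letting $k\to\infty$ proves the first claim.

Now let $v_1,\dots,v_k\in V$ satisfy $\exp v_1\cdots\exp v_k=e$ in $\exp\mathfrak c$. Lift them to $\mathfrak h$, and put $g_n=\exp(nv_1)\cdots\exp(nv_k)\in H$. By (N1) and (N2), $|\bar g_n|_Q=o(n)$. Lemma 2.3(i) gives $|g_n|=o(n)$, so $|c(g_n,\cdot)|=o_P(n)$.

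By the first claim, $\delta_{1/n}\overline{c(g_n,\cdot)}$ tends in probability to $\exp Lv_1\cdots\exp Lv_k\in\exp\mathfrak c'$. This product is therefore trivial. So the homomorphism defined by $L$ on a free nilpotent Lie group over $V$, of sufficiently large step, factors through $\exp\mathfrak c$. The same holds for $L'$, and Lemma 4.2(ii) completes the proof. ∎

**Lemma 4.4.** *There is a Borel map $b:X\to G'$ such that the cocycle $\tilde c(g,x)=b(g\cdot x)^{-1}c(g,x)b(x)$ has the following properties.*

*(i) For each $h\in H$, we have $\tilde c(h,\cdot)\in H'$ almost everywhere.*

*(ii) If $v\in\mathfrak h$, and $v'\in\mathfrak h'$ lifts $Lv$, then $|\tilde c(\exp nv,\cdot)\exp(-nv')|=o_P(n)$.*

*(iii) The functions $|\tilde c(g,\cdot)|/(1+|g|)$, $g\in G$, form a tight family.*

*Proof.* Since $L$ is invertible, we can choose $v_0\in\mathfrak h$ such that no root of $G'$ vanishes at $Lv_0$. Put $a=\exp v_0$. Oseledets' theorem gives a measurable splitting $\mathfrak g'=\bigoplus_\lambda E_\lambda(x)$ such that, for $0\ne Y\in E_\lambda(x)$,
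$$\|\operatorname{Ad}c(a^n,x)Y\|=e^{\lambda n+o(|n|)}\qquad(n\to\pm\infty).$$
It follows that $[E_0,E_\lambda]\subset E_\lambda$. Since $\operatorname{Ad}$ is trivial on $V'$, it also follows that $E_0$ maps onto $V'$. Pick $Z\in E_0(x)$ above $Lv_0$.

Fix a full flag of ideals of $\mathfrak g'$. Each ideal is invariant under the cocycle, so it is the sum of its intersections with the $E_\lambda$. On a successive quotient with character $\alpha'$, both the Lyapunov exponent and the eigenvalue of $\operatorname{ad}Z$ equal $\alpha'(Lv_0)$. Thus $E_0(x)$ is the generalized kernel of $\operatorname{ad}Z$. As no root vanishes on $Z$, it is a Cartan subalgebra. Choose $b(x)$ measurably with $\operatorname{Ad}(b(x))\mathfrak h'=E_0(x)$.

For $g=h\in H$, the first factor on the right of (4.2) has length $o_P(|n|)$. Along subsequences $n\to\pm\infty$, its length is $o(|n|)$ almost everywhere. Hence $\operatorname{Ad}c(h,x)E_0(x)=E_0(h\cdot x)$. So $\tilde c(h,x)$ normalizes $\mathfrak h'$, which proves (i).

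For (ii), the element in question lies in $H'$. By Lemma 4.3, its image in $Q'$ has length $o_P(n)$. Cut $\tilde c(\exp nv,x)$ into $k$ blocks as in that lemma. Each block lies in $H'$, and its length in $G'$ is at most $m(x)n/k+o_P(n)$. By Lemma 2.3(i) and the triangle inequality in $H'$,
$$\log\big(2+|\tilde c(\exp nv,x)|_{H'}\big)\le Cm(x)n/k+o_P(n).$$
As $k$ is arbitrary, a second use of Lemma 2.3(i) gives (ii).

Part (iii) follows from Markov's inequality, since $b(g\cdot x)$ has the same law as $b(x)$. ∎

**Lemma 4.5.** *(i) For each $\eta>0$ there is $C_\eta$ with the following property. For each $r\ge1$ there is a set $X_r$ with $\mu(X_r)>1-\eta$ such that*
$$x,\ g\cdot x\in X_r\ \text{ and }\ |\tilde c(g,x)|\le r\quad\Longrightarrow\quad|g|\le C_\eta r .$$

*(ii) There are constants $R_0$ and $C$ with the following property. Let $S\subset G$ be finite and $R_0$-separated, and let $A'\subset G'$ be compact. If $\mu\{\tilde c(g,\cdot)\in A'\}\ge1/4$ for all $g\in S$, then $\#S\le C\rho(B'_1A')$.*

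*Proof.* Apply Lemma 4.1 to $\ell=|c'_0|$. The resulting functions $M_r/r$ are tight on $X$. Let $X_r$ be the set where $|b|\le R$, $|\pi|\le R$ and $M_{r+2R}\le R'r$, with $R$ and then $R'$ large in terms of $\eta$. Under the hypothesis of (i) we have $|c(g,x)|\le r+2R$, and (4.1) gives $|g|\le2R+2R'r$.

For (ii), take $\eta=1/8$, $r=2$ and $R_0=2C_\eta$. For some $x$, at least $\#S/8$ elements $g\in S$ satisfy both $\tilde c(g,x)\in A'$ and $g\cdot x\in X_2$. We have
$$\tilde c(g_1,x)\,\tilde c(g_2,x)^{-1}=\tilde c(g_1g_2^{-1},g_2\cdot x).\tag{4.3}$$
By (i), the corresponding points $\tilde c(g,x)$ are distinct and $2$-separated. The sets $B'_1\tilde c(g,x)$ are therefore disjoint subsets of $B'_1A'$. ∎

## 5 Classification

We first establish the invariance of the type, with no hypothesis on the structure of the groups.

**Theorem 5.1.** *Virtually polycyclic groups that are IME have the same type.*

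*Proof.* Their models have an ergodic $L^1$ coupling. By Lemma 4.3, it suffices to show that $\mathcal B'\circ L=\mathcal B$.

Take $v_0=0,v_1,\dots,v_k\in\mathfrak h$, and lifts $v_i'\in\mathfrak h'$ of $Lv_i$ with $v_0'=0$. Put $a_i=\exp v_i$ and
$$\Phi=\sum_{\beta\in\mathcal B}\max_i\beta(v_i)=\sum_\alpha(\dim\mathfrak g_\alpha)\max_i\alpha(v_i),\qquad d_n(g,h)=\max_i|a_i^ngh^{-1}a_i^{-n}| .$$
Define $a'_i$, $\Phi'$ and $d'_n$ from the $v'_i$ in the same way. We claim that $\Phi\le\Phi'$.

Fix $\varepsilon>0$. Suppose that $u\in N$ and $d_n(u,e)\le\varepsilon n$. By Lemma 2.3(i), $\|\operatorname{Ad}(a_i^n)\log u\|\le e^{C\varepsilon n}$ for every $i$, once $n$ is large. Looking at each root space, we see that the set of such $u$ has measure at most $e^{-n\Phi+C\varepsilon n+o(n)}$ in $N$. Hence $N\cap B_1$ contains a finite set $S$, with mutual $d_n$-distances greater than $\varepsilon n$, such that
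$$\#S\ge e^{n\Phi-C\varepsilon n-o(n)}.$$

In $G'$, the root decomposition shows that $\{g':d'_n(g',e)\le1\}$ has measure at least $e^{-n\Phi'-o(n)}$. So a subset of a fixed ball $B'_R$, with mutual $d'_n$-distances greater than $2$, has at most $e^{n\Phi'+o(n)}$ points.

Apply Lemma 4.5(i) with $\eta=1/(8k+8)$ and $r=\varepsilon n/C_\eta$. By Lemma 4.4, there is $R$ such that, for large $n$ and each $g\in S$, the following hold for all $i$ with probability at least $1/2$:
$$|\tilde c(g,x)|\le R,\qquad a_i^ng\cdot x\in X_r,\qquad|\tilde c(a_i^n,g\cdot x)\,a_i'^{-n}|\le r/3 .$$
Fix $x$ for which they hold for at least half of the elements of $S$.

Let $g,h$ be two of these elements, and suppose that $d'_n(\tilde c(g,x),\tilde c(h,x))\le2$. Then
$$|\tilde c(a_i^ng,x)\,\tilde c(a_i^nh,x)^{-1}|\le 2r/3+2\le r$$
for all $i$. By (4.3) and Lemma 4.5(i), $d_n(g,h)\le\varepsilon n$, so $g=h$. Thus $\#S\le e^{n\Phi'+o(n)}$. Letting $\varepsilon\to0$ proves the claim. Since $L'=L^{-1}$, symmetry gives $\Phi=\Phi'$.

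We have shown that
$$\sum_{\beta\in\mathcal B}\varphi(\beta)=\sum_{\beta'\in\mathcal B'}\varphi(\beta'\circ L)$$
whenever $\varphi$ is the support function of a finite subset of $V$ containing $0$. By approximation, the same holds for compact convex sets containing $0$. Any smooth, positively $1$-homogeneous function on $V^*\setminus\{0\}$ becomes such a support function after adding a large multiple of a Euclidean norm. So the identity holds for all these functions.

Each of $\mathcal B$ and $\mathcal B'\circ L$ has at most one element on any ray. Taking $\varphi$ supported near a single ray shows that the two sets coincide. ∎

**Theorem 5.2.** *Let $\Gamma'$ be a horospherical virtually polycyclic group of exponential growth. A virtually polycyclic group $\Gamma$ is IME to $\Gamma'$ if and only if it is horospherical and has the same type as $\Gamma'$.*

*Proof.* Sufficiency is Theorem 3.2. For necessity, identify the two types by Theorem 5.1. We must verify (H1) and (H2) for $G$. Recall that $H'=Q'$.

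**Step 1.** Let $v\in\mathfrak h$ be regular. Put $a=\exp v$ and
$$\mathfrak n_+(v)=\bigoplus_{\alpha(v)>0}\mathfrak g_\alpha,\qquad\lambda=\sum_\beta\max(\beta(v),0).$$
We claim that $\mathfrak n_+=\mathfrak n_+(v)$ is an ideal of $\mathfrak n$.

Suppose not. Choose $W\in\mathfrak n_+$ and $Z_1,\dots,Z_j\in\mathfrak n$, with $j$ maximal, such that
$$Y=[Z_j,[\dots,[Z_1,W]]]\notin\mathfrak n_+ .$$
Then $[\mathfrak n,Y]\subset\mathfrak n_+$, so $\mathfrak m=\mathfrak n_+\oplus\mathbb RY$ is a subalgebra. Take $\theta>0$ smaller than every positive value $\alpha(v)$. The set
$$P_n=a^n(B_1\cap\exp\mathfrak n_+)\,a^{-n}\,\exp([0,e^{\theta n}]Y)$$
has measure comparable to $e^{(\lambda+\theta)n}$ in $\exp\mathfrak m$. It therefore contains an $R_0$-separated set $S$ with $\#S\gtrsim e^{(\lambda+\theta)n}$.

In a free nilpotent group on $W,Z_1,\dots,Z_j$, the element $\exp Y$ is a finite product of exponentials of multiples of the generators. Substituting $tW$ for $W$ expresses $\exp(tY)$ in the same way. For large $n$ and $|t|\lesssim e^{\theta n}$, we have $\exp(tW)\in a^nB_1a^{-n}$. Hence $P_n\subset(B_1a^nB_1a^{-n})^k$, with $k$ independent of $n$.

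Fix $\varepsilon>0$, and let $n$ be large and $g\in P_n$. By Lemma 4.4, with probability at least $1/2$, $\tilde c(g,x)$ is a product of $4k$ factors of two alternating sorts. Those of the first sort lie in a fixed ball. Those of the second sort lie in $Q'$ and have length $O(n)$, and their abelianizations are within $\varepsilon n$ of $nLv$ and $-nLv$ in turn.

Each initial subproduct thus has abelianization within $C\varepsilon n$ of $0$ or $nLv$. Consequently, $\tilde c(g,x)$ lies in
$$A'=\Big(\prod_\beta\phi'_{t_\beta}(K_\beta)\Big)\{q\in Q':|q|_{Q'}\le Cn\},\qquad t_\beta\log2=n\max(\beta(v),0)+C\varepsilon n,$$
where the $K_\beta\subset N'_\beta$ are fixed compact sets.

The set $B'_1A'$ lies in a set of the same form, so its measure is at most $e^{\lambda n+C\varepsilon n+o(n)}$. For small $\varepsilon$ this contradicts Lemma 4.5(ii), and the claim follows.

For distinct $\beta,\gamma\in\mathcal B$, choose a regular $v$ with $\beta(v)>0>\gamma(v)$. Then $[\mathfrak n_\beta,\mathfrak n_\gamma]\subset\mathfrak n_+(v)\cap\mathfrak n_+(-v)=0$. This is (H1).

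**Step 2.** Let $u\in N_\beta$. We show that $\tilde c(u,\cdot)\in Q'N'_\beta$ almost everywhere. Write $\tilde c(u,x)=q(x)u'(x)$, with $q(x)\in Q'$ and $u'(x)\in N'$. For $a\in H$, put $h_n=\tilde c(a^n,x)\in Q'$. The cocycle identity and Lemma 4.4(i) give
$$\tilde c(a^nua^{-n},a^n\cdot x)\in Q'\,h_nu'(x)h_n^{-1}.\tag{5.1}$$

Given $\gamma\ne\beta$, choose $a$ with $\beta(a)<0<\gamma(a)$. As $n\to\infty$, we have $a^nua^{-n}\to e$, so the left side of (5.1) is tight. But $\gamma(h_n)\to\infty$ in probability. Therefore the $N'_\gamma$-component of $u'(x)$ is trivial.

**Step 3.** Suppose that (H2) fails. Then there are $a\in H$ with $\beta(a)=0$, and $u\in N_\beta$ not commuting with $a$. Since $a$ acts unipotently on $\mathfrak n_\beta$, the sequence $u_n=a^nua^{-n}$ is polynomial and nonconstant. By Lemma 2.3(i), $|u_n|\lesssim\log(2+|n|)$.

Consider the last term of the lower central series of $N_\beta$ that contains every $u^{-1}u_n$. Modulo the next term, $u^{-1}u_n$ is a nonconstant vector-valued polynomial $p(n)$, and $u_m^{-1}u_n$ is $p(n)-p(m)$. So, uniformly in $m$, only boundedly many $n$ satisfy $|u_m^{-1}u_n|\le R_0$.

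The variables $\beta(h_{-n})$ and $-\beta(h_n)$ have the same law. So for each $n\ge1$, at least one index $m\in\{n,-n\}$ satisfies $\mu\{\beta(h_m)\le0\}\ge1/2$. Call such indices *good*.

Because $G'$ is horospherical, on the event $\beta(h_m)\le0$ the element $h_m$ acts on $N'_\beta$ as $\phi'_t$ for some $t\le0$. By (5.1) and Step 2, there is a compact $K\subset N'_\beta$ such that $\tilde c(u_m,\cdot)\in Q'K$ with probability at least $3/8$, for all good $m$.

Now $\tilde c(u_m^{-1},\cdot)$ has the law of $\tilde c(u_m,\cdot)^{-1}$. By Lemma 4.4(iii), for good $m$ with $|m|\le M$, it lies with probability at least $1/4$ in
$$A'=K^{-1}\{q\in Q':|q|_{Q'}\le C\log M\}.$$
The corresponding elements $u_m^{-1}$ contain an $R_0$-separated set of size $\gtrsim M$. On the other hand, $\rho(B'_1A')\lesssim(\log M)^C$. For large $M$ this contradicts Lemma 4.5(ii). Hence (H2) holds. ∎

We conclude with some explicit cases.

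**Corollary 5.3.**

*(i) Let $A\in GL_n(\mathbb Z)$ and $A'\in GL_{n'}(\mathbb Z)$ each have an eigenvalue off the unit circle. Then $\mathbb Z^n\rtimes_A\mathbb Z$ and $\mathbb Z^{n'}\rtimes_{A'}\mathbb Z$ are IME if and only if the complex Jordan blocks of $A$ and $A'$ with eigenvalues of modulus one have the same sizes, counted with multiplicity.*

*(ii) Let $\mathbb Z^d$ act on $\mathbb Z^n$ by semisimple matrices, with complex characters $\chi_1,\dots,\chi_n$, of which $n_0<n$ are unitary. Regard the nonzero $\log|\chi_j|$ as forms on $\mathbb R^d\oplus\mathbb R^{n_0}$, and add up those on each ray. The resulting configuration, up to linear isomorphism, is a complete IME invariant for the groups $\mathbb Z^n\rtimes\mathbb Z^d$ of this kind.*

*(iii) For number fields $K,K'$ of positive unit rank, $\mathcal O_K\rtimes\mathcal O_K^\times$ and $\mathcal O_{K'}\rtimes\mathcal O_{K'}^\times$ are IME if and only if the unit ranks agree.*

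*In each case, IME implies $L^p$ measure equivalence for all finite $p$.*

*Proof.* After passing to a subgroup of finite index, an action of $\mathbb Z^d$ on $\mathbb Z^n$ extends to an action of $\mathbb R^d$ on $\mathbb R^n$. Removing its elliptic part gives a model $\mathbb R^n\rtimes\mathbb R^d$. The roots are the nonzero $\log|\chi_j|$, and $Q=W_0\rtimes\mathbb R^d$, where $W_0$ is the generalized eigenspace of the unitary characters. The model is horospherical if $d=1$ or if the action is semisimple. In the latter case $Q$ is abelian, and (ii) follows.

In (i), $Q$ is the Carnot group determined by the nilpotent part of $A$ on $W_0$. The set $\mathcal B$ is a pair $\pm\beta$ with kernel $W_0$. An isomorphism of types preserves $W_0$, and hence the Jordan type. Conversely, a nilpotent matrix is conjugate to each of its nonzero multiples. So equal Jordan types give an isomorphism $Q\to Q'$ that matches the forms.

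In (iii), let $d$ be the unit rank. By Dirichlet's theorem, $Q=\mathbb R^d$, and $\mathcal B$ consists of $d+1$ forms that span $V^*$ and have sum zero. Any two such configurations are linearly isomorphic.

The last assertion follows from Theorem 3.2. ∎

**Remark 5.4.** Fix a hyperbolic matrix $A\in SL_2(\mathbb Z)$, and put $\Lambda=\mathbb Z^2\rtimes_A\mathbb Z$.

(i) Let $(s,t)\in\mathbb Z^2$ act on $\mathbb Z^{2k}$ by $\bigoplus_{j=1}^kA^{s+jt}$. Then $\#\mathcal B=2k$, so these groups lie in infinitely many IME classes.

(ii) A virtually polycyclic group is IME to $\Lambda$ exactly when its model is $(N_+\times N_-)\rtimes\mathbb R$, with $\mathbb R$ expanding $N_+\ne\{e\}$ and contracting $N_-$. By [9], these are also exactly the virtually polycyclic groups that are IME to the lamplighter group.

(iii) Neither (H1) nor (H2) is determined by the type. The extension of the integer Heisenberg group by an automorphism inducing $A$ has the type of $\Lambda$, but violates (H1). The group $\mathbb Z^4\rtimes\mathbb Z^2$ defined by $\left(\begin{smallmatrix}A&0\\0&A\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}I&I\\0&I\end{smallmatrix}\right)$ has the type of $\Lambda\times\mathbb Z$, but violates (H2). Neither pair is IME.

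(iv) Quasi-isometric amenable groups have a coupling with bounded cocycles [18]. The necessary conditions in Theorems 5.1 and 5.2 therefore apply to quasi-isometry as well.
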